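\documentclass[12pt, a4paper, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm,cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Growth Exponent of Simple Closed Geodesics]{The Growth Exponent of Simple Closed Geodesics in a Homology Class}
\author{Claude}
\date{Autonomous unpublished manuscript}
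\keywords{Hyperbolic surface, simple closed geodesics, mapping class group, foliated Laplacian, Lyapunov exponents.}
\subjclass[2020]{57K20, 53C22, 32G15, 37D40}

\begin{abstract}
By a theorem of Mirzakhani, a hyperbolic surface of genus $g$ with $n$ punctures carries on the order of $L^{6g-6+2n}$ simple closed geodesics of length $\le L$. Let $h_{g,n}(L,x)$ count those which lie in the homology class $x$ of a given non-separating curve. Patsankov obtained lower bounds for this function with exponent $6g-8+2n$ in general and $3.011\ldots$ for the twice-punctured torus. We prove that, on every surface of positive genus other than the once-punctured torus,
\[ L^{\delta-\varepsilon}\ll h_{g,n}(L,x)\ll L^{\delta},\qquad 6g-7+2n<\delta<6g-6+2n, \]
where $\delta$ depends only on $g$ and $n$. We express $\delta$ through the bottom of the spectrum of a foliated Laplacian and estimate it using Lyapunov exponents of the Hodge bundle. For the twice-punctured torus this gives
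\[ h_{1,2}(L,x)\gg L^{3+1/\sqrt3}=L^{3.57735\ldots}, \]
which exceeds the order $L^{3.5}$ suggested by numerical experiments.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, and let $X$ be a complete hyperbolic metric of finite area on it. For $x\in H_1(S_{g,n},\Z)$ we write $h_{g,n}(L,x)$ for the number of oriented simple closed geodesics in the class $x$ whose length does not exceed $L$. This paper is concerned with the exponent of growth of $h_{g,n}(L,x)$ as $L\to\infty$.

If one of the two restrictions on the geodesics is dropped, the answer is known. The number of all primitive closed geodesics of length $\le L$ is asymptotic to $e^L/L$, by the theorem of Delsarte, Huber and Selberg (see \cite{Bus}). Phillips and Sarnak \cite{PS} showed that on a closed surface a single homology class contains on the order of $e^L/L^{g+1}$ of them. So fixing the class does not change the exponential rate. For simple closed geodesics, Mirzakhani \cite{Mirz} proved that the counting function is asymptotic to $cL^{D}$, where
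\[ D=6g-6+2n. \]

The two restrictions were first combined by Patsankov \cite{P}, from whom we take the following term.

\begin{definition}
A class $x\in H_1(S_{g,n},\Z)$ is \textit{strictly primitive} if it maps to a primitive class $\bar x$ of the closed surface obtained by filling in the punctures.
\end{definition}

These are the classes of non-separating simple closed curves. For such $x$, Theorems 1.2 and 1.3 of \cite{P} give
\begin{gather*}
L^{D-2}\ll h_{g,n}(L,x)\ll L^{D}\qquad (g\ge1,\ g+n\ge3),\\
h_{1,2}(L,x)\gg L^{3.011057\ldots}.
\end{gather*}
The upper bound is Mirzakhani's, and the last estimate comes from a study of the cycle complex. We know of no better bounds in the literature. Patsankov asked whether $h_{g,n}(L,x)$ has the same order $L^D$ as the total count. Our first theorem answers this in the negative, with a power saving. It also shows that a growth exponent exists, and raises the exponent in the general lower bound by more than one.

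\begin{theorem}\label{th_general}
Let $g\ge1$ and $D=6g-6+2n\ge4$. There is a number $\delta_{g,n}$ with
\[ D-1<\delta_{g,n}<D \]
such that for every hyperbolic metric $X$ on $S_{g,n}$, every strictly primitive class $x$ and every $\varepsilon>0$,
\[ L^{\delta_{g,n}-\varepsilon}\ll h_{g,n}(L,x)\ll L^{\delta_{g,n}}. \]
\end{theorem}

\begin{remark}
The only hyperbolic surface of positive genus with $D<4$ is $S_{1,1}$, where each strictly primitive class contains a single simple geodesic. By \cite[Proposition 3.4]{P}, our estimates carry over to surfaces with $b$ geodesic boundary components, with $n+b$ in place of $n$.
\end{remark}

The exponent has a spectral description. Let $\Q$ be the space of unit area quadratic differentials over the Teichm\"uller space of $S_{g,n}$, and let $\Gamma_x$ be the stabilizer of $x$ in the pure mapping class group. Denote by $\lambda_{g,n}$ the bottom of the $L^2$-spectrum of the Laplacian along Teichm\"uller discs on $\Gamma_x\bs\Q$ (see Section \ref{sec_laplacian}). Denote by $\Lambda_{g,n}$ the sum of the $g$ non-negative Lyapunov exponents of the Hodge bundle $H^1_+$ over the principal stratum of quadratic differentials (see Section \ref{sec_hodge}).

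\begin{theorem}\label{th_spectral}
Under the assumptions of Theorem \ref{th_general},
\[ \delta_{g,n}=D-1+\sqrt{1-\lambda_{g,n}}\qquad\text{and}\qquad \lambda_{g,n}\le\frac{2g}{g+1}\,\Lambda_{g,n}. \]
In particular, $D-\delta_{g,n}=O(n^{-1/2})$ as $n\to\infty$ with $g$ fixed.
\end{theorem}

For the twice-punctured torus one has $\Lambda_{1,2}=2/3$. This leads to our main result.

\begin{theorem}\label{th_main}
We have $3+1/\sqrt3<\delta_{1,2}<4$. Consequently, for every hyperbolic metric on $S_{1,2}$ and every strictly primitive class $x$,
\[ h_{1,2}(L,x)\gg L^{3+1/\sqrt3}=L^{3.57735\ldots}. \]
\end{theorem}

A version for tori with any number of punctures is Theorem \ref{th_torus}.

\begin{remark}
In \cite{P} the quantity $\log_2\bigl(h_{1,2}(2L,x)/h_{1,2}(L,x)\bigr)$ was computed for $L\le190$, and it seemed to approach a value near $3.5$. By Theorem \ref{th_general}, if this quantity has a limit, then the limit is $\delta_{1,2}$. Theorem \ref{th_main} therefore rules out the value $3.5$. We do not determine $\delta_{1,2}$ exactly, and our lower bound for $D-\delta_{g,n}$ is not explicit.
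\end{remark}

Let us sketch the proofs, which do not use the cycle complex. We first show that counting simple geodesics in the class $x$ is equivalent, up to constants, to counting points of a $\Gamma_x$-orbit in a Teichm\"uller ball of radius $\log L$. Next, for an arbitrary subgroup $H$ of the mapping class group, we compare the orbit count with the matrix coefficients of the Teichm\"uller flow on $L^2(H\bs\Q)$. The flow is part of an action of $\mathrm{SL}_2(\R)$, so the decay of these coefficients is governed by the bottom of the spectrum. It then remains to estimate $\lambda_{g,n}$. A free product of two curve stabilizers inside $\Gamma_x$ gives $\lambda_{g,n}<1$. Subharmonicity of the logarithm of the Hodge norm of $\bar x$, combined with the spectral gap on moduli space, gives $\lambda_{g,n}>0$. Test functions built from the same Hodge norm give the bound in terms of $\Lambda_{g,n}$.

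Several steps have known models. The formula in Theorem \ref{th_spectral} is an analogue of the Elstrodt--Patterson--Sullivan formula for hyperbolic manifolds \cite{Sul}. Counting orbit points through matrix coefficients is Margulis's method, carried out for the whole mapping class group in \cite{ABEM}; for subgroups see \cite{GMa}. Existence of the orbital growth rate for groups with a contracting element is due to Yang \cite{Yang}. The use of a divergent subgroup to produce a strict gap follows Dal'bo, Otal and Peign\'e \cite{DOP}. The link between amenability of a covering and the bottom of its spectrum goes back to Brooks \cite{Br}. In terms of growth rates it was developed in \cite{CDST} for Gromov hyperbolic spaces and in \cite{Cou} for actions with a contracting element. The variational formulas for the Hodge norm are Forni's \cite{Fo}, and the values of $\Lambda_{g,n}$ are taken from Chen, M\"oller and Sauvaget \cite{CMS}.

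For functions of $L$, the notation $f_1\ll f_2$ means that $f_1(L)\le Cf_2(L)$ for some constant $C$ and all large $L$. Constants may depend on the surface, the metric, the class $x$ and the exponent under consideration.

The paper is organized as follows. Section \ref{sec_prelim} contains background on measured foliations, quadratic differentials, the foliated Laplacian and the Hodge norm. Theorems \ref{th_general} and \ref{th_spectral} are proved in Section \ref{sec_general}, and Theorem \ref{th_main} in Section \ref{sec_torus}.

\section{Preliminaries}\label{sec_prelim}

From now on $S=S_{g,n}$ with $g\ge1$ and $D\ge4$, and $\bar S$ is the corresponding closed surface. The metric $X$ and the strictly primitive class $x$ are fixed. The letter $\Gamma$ stands for the pure mapping class group of $S$, whose elements fix every puncture.

\subsection{Curves and foliations on surfaces}

General references for this subsection are \cite{FM, FLP}. A \textit{curve} is an isotopy class of essential non-peripheral simple closed curves. The class $x$ contains an oriented curve: represent $\bar x$ by a simple closed curve and push it across the punctures as often as needed. Every curve in the class $x$ is non-separating, and $\Gamma$ is transitive on oriented non-separating curves. Hence the oriented curves in the class $x$ form one $\Gamma_x$-orbit, and the groups $\Gamma_x$ for different $x$ are conjugate.

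Let $\MF$ be the space of nonzero measured foliations on $S$. The hyperbolic length $\ell=\ell_X$ and the geometric intersection number $i(\cdot,\cdot)$ extend continuously and homogeneously from curves to $\MF$. We identify the compact space $\PMF$ of projective classes with $\Sigma=\{\ell=1\}$, and write $[\xi]=\xi/\ell(\xi)$. The Thurston measure $\mu$ on $\MF$ is $\Gamma$-invariant and has full support. In the coordinates $\tau\xi$, where $\tau>0$ and $\xi\in\Sigma$, it is a constant multiple of $\tau^{D-1}d\tau\,d\nu(\xi)$. Here $\nu$ is a probability measure on $\Sigma$ without atoms.

A pair $(\xi,\eta)$ is \textit{filling} if $i(\xi,\zeta)+i(\eta,\zeta)>0$ for all $\zeta\in\MF$. Filling pairs form an open set $\mathcal F\subset\MF\times\MF$. We call $\eta$ \textit{uniquely ergodic} if $i(\eta,\zeta)=0$ only for multiples $\zeta$ of $\eta$. In that case $(\xi,\eta)$ is filling whenever $[\xi]\ne[\eta]$. The invariant foliations of a pseudo-Anosov class are uniquely ergodic, and so is $\nu$-almost every foliation \cite{Mas, LM}.

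\begin{lemma}\label{le_compact}
There is a compact set $\mathcal K\subset\mathcal F\cap(\Sigma\times\Sigma)$, symmetric under exchange of the factors, such that $\nu\{\eta\mid(\xi,\eta)\in\mathcal K\}\ge3/4$ for every $\xi\in\Sigma$.
\end{lemma}
\begin{proof}
Exhaust $\mathcal F\cap(\Sigma\times\Sigma)$ by an increasing sequence of symmetric, open, relatively compact subsets $U_k$. The functions $\xi\mapsto\nu\{\eta\mid(\xi,\eta)\in U_k\}$ are lower semicontinuous and increase to $1$ at every point. Since $\Sigma$ is compact, one of them exceeds $3/4$ everywhere. Take for $\mathcal K$ the closure of the corresponding $U_k$.
\end{proof}

Let $\T$ be the Teichm\"uller space of $S$ with the Teichm\"uller metric $d$. We regard $X$ as a point of $\T$. For $\phi\in\Gamma$ and a subgroup $H\subset\Gamma$, put
\[ \|\phi\|=e^{d(X,\phi X)},\qquad N_H(L)=\#\{\phi\in H\mid\|\phi\|\le L\}. \]
Then $\|\phi^{-1}\|=\|\phi\|$ and $\|\phi\psi\|\le\|\phi\|\,\|\psi\|$. Fix a finite collection $\sigma$ of simple closed geodesics which cuts $S$ into discs and once-punctured discs. Lengths and intersection numbers of collections are defined by summation.

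\begin{lemma}\label{le_norm}
There is $C>0$ such that for all $\phi\in\Gamma$ and $\xi\in\MF$,
\[ \ell(\phi\xi)\le C\|\phi\|\,\ell(\xi),\qquad \|\phi\|\le C\ell(\phi\sigma). \]
\end{lemma}
\begin{proof}
The functions $\ell$, $i(\cdot,\sigma)$ and $\mathrm{Ext}_X^{1/2}$, where $\mathrm{Ext}$ is extremal length, are positive, continuous and homogeneous on $\MF$. So their ratios are bounded. Kerckhoff's formula $e^{2d(X,Y)}=\sup_\xi\mathrm{Ext}_Y(\xi)/\mathrm{Ext}_X(\xi)$ (see \cite{Ker}) then shows that $\|\phi\|$ is comparable to $\sup_\xi\ell(\phi\xi)/\ell(\xi)$. This gives the first inequality. By compactness, $i(\xi,\eta)\le C_1\ell(\xi)\ell(\eta)$. Hence
\[ \ell(\phi^{-1}\xi)\le C_2\,i(\phi^{-1}\xi,\sigma)=C_2\,i(\xi,\phi\sigma)\le C_1C_2\,\ell(\xi)\ell(\phi\sigma), \]
and the second inequality follows from $\|\phi\|=\|\phi^{-1}\|$.
\end{proof}

\subsection{Quadratic differentials}

Let $\pi\colon\Q\to\T$ be the bundle of unit area holomorphic quadratic differentials with at most simple poles at the punctures. Its fibres are compact, and $\Gamma$ acts on it properly discontinuously. The group $G=\mathrm{SL}_2(\R)$ acts continuously on $\Q$, and the two actions commute. Put $K=\mathrm{SO}(2)$ and $a_t=\mathrm{diag}(e^t,e^{-t})$. The map $\pi$ is $K$-invariant, and $t\mapsto\pi(a_tq)$ is a unit speed geodesic. We use two classical facts (see \cite{GM, Mas, Ve} and the accounts in \cite{LM, ABEM}).

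\begin{enumerate}
\item Passing to the vertical and horizontal foliations is a $\Gamma$-equivariant homeomorphism from $\Q$ onto $\{(\xi,\eta)\in\mathcal F\mid i(\xi,\eta)=1\}$. Under this identification $a_t(\xi,\eta)=(e^t\xi,e^{-t}\eta)$.
\item The Masur--Veech measure
\[ m(E)=\mathrm{const}\cdot(\mu\times\mu)\{(\tau\xi,\tau\eta)\mid(\xi,\eta)\in E,\ 0<\tau\le1\} \]
is invariant under $G$ and $\Gamma$, has full support, and has finite mass on $\M=\Gamma\bs\Q$.
\end{enumerate}

Functions on $H\bs\Q$ are identified with $H$-invariant functions on $\Q$. The measures induced by $m$ on these quotients are normalized so that $\M$ has mass one and, for $H\subset H'\subset\Gamma$,
\begin{equation}\label{eq_unfold}
\int_{H\bs\Q}f\,dm=\int_{H'\bs\Q}\ \sum_{\phi\in H\bs H'}f(\phi q)\,dm(q).
\end{equation}

\subsection{The foliated Laplacian}\label{sec_laplacian}

Let $\partial_1$ and $\partial_2$ be the derivatives on $\Q$ along the one-parameter subgroups of $G$ generated by
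\[ W_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad W_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}. \]
For a real function $f$ we set
\[ \nabla f=\partial_1f-\ii\,\partial_2f,\qquad \Delta f=\partial_1^2f+\partial_2^2f. \]
On $K$-invariant functions $\Delta$ is the Casimir operator. Equivalently, it is the Laplacian along Teichm\"uller discs for the metric of curvature $-4$.

The Teichm\"uller disc of $q$ is the holomorphic map $z\mapsto Y_z\in\T$, $|z|<1$, defined by the Beltrami coefficient $z|q|/q$. We have $\pi(\exp(t_1W_1+t_2W_2)q)=Y_z$ with $z=t_1+\ii t_2+O(|t|^3)$. So for a smooth real function $u$ on $\T$, viewed as a function on $\Q$,
\begin{equation}\label{eq_disc}
\nabla u(q)=2\,\partial_zu(Y_z)\big|_{z=0},\qquad \Delta u(q)=4\,\partial_z\partial_{\bar z}u(Y_z)\big|_{z=0}.
\end{equation}
The discs are holomorphic and depend continuously on $q$. Therefore all iterated derivatives of $u$ along $G$ are continuous on $\Q$.

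Let $H\subset\Gamma$. Denote by $\D(H)$ the space of real, $K$-invariant, compactly supported continuous functions on $H\bs\Q$ having continuous derivatives of all orders along $G$. The operator $-\Delta$ is non-negative and essentially self-adjoint on the smooth vectors of the space $L^2(H\bs\Q)^K$ of $K$-invariant functions. Convolution with smooth compactly supported bi-$K$-invariant functions on $G$ shows that $\D(H)$ is a core for it. Hence the bottom of its spectrum is
\begin{equation}\label{eq_rayleigh}
\lambda(H)=\inf_{0\ne f\in\D(H)}\frac{\|\nabla f\|^2}{\|f\|^2}.
\end{equation}
We define $\lambda_{g,n}=\lambda(\Gamma_x)$. This number depends neither on $X$ nor on $x$.

Let $\rho_f$ be the spectral measure of $f\in L^2(H\bs\Q)^K$ for $-\Delta$. As in every unitary representation of $G$ (see \cite[Chapter IV]{He} and \cite[Section 3]{AG}),
\begin{equation}\label{eq_spherical}
\langle f\circ a_t,f\rangle=\int_{[0,\infty)}\Phi_\lambda(t)\,d\rho_f(\lambda),
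\end{equation}
where the spherical functions are
\[ \Phi_{1-s^2}(t)=\frac1{2\pi}\int_0^{2\pi}\bigl(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta\bigr)^{(s-1)/2}d\theta,\qquad s\in[-1,1]\cup\ii\R. \]
The integral is even in $t$ and in $s$.

\begin{lemma}\label{le_decay}
Let $f\in L^2(H\bs\Q)^K$ be real and let $0<s\le1$.
\begin{enumerate}
\item If $\rho_f$ is supported in $[1-s^2,\infty)$, then $|\langle f\circ a_t,f\rangle|\le C_se^{(s-1)|t|}\|f\|^2$, where $C_s$ depends only on $s$.
\item If $\rho_f([0,1-s^2])>0$, then $\langle f\circ a_t,f\rangle\ge ce^{(s-1)t}$ for some $c>0$ and all large $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t\ge0$. The expression in brackets lies between $e^{2t}\cos^2\theta$ and $e^{2t}$, so
\[ e^{(s-1)t}\le\Phi_{1-s^2}(t)\le C_se^{(s-1)t},\qquad C_s=\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^{s-1}d\theta. \]
For real $s$ the integral defining $\Phi_{1-s^2}(t)$ is positive, even and convex in $s$. Thus $\Phi_\lambda(t)$ is positive and non-increasing in $\lambda\in[0,1]$. For $\lambda\ge1$ we have $|\Phi_\lambda(t)|\le\Phi_1(t)$. Now \eqref{eq_spherical} gives (1). It also gives
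\[ \langle f\circ a_t,f\rangle\ge\rho_f([0,1-s^2])\,e^{(s-1)t}-C_{s/2}\,e^{(s/2-1)t}\|f\|^2, \]
which implies (2).
\end{proof}

\begin{theorem}[Avila--Resende \cite{AR}, Avila--Gou\"ezel \cite{AG}]\label{th_gap}
The action of $G$ on $\M$ has a spectral gap: the spectrum of $-\Delta$ on the orthogonal complement of the constants in $L^2(\M)^K$ is bounded away from zero.
\end{theorem}

By Lemma \ref{le_decay}(1), there is then $t_0>0$ such that $\langle F\circ a_{t_0},F\rangle\le\frac12\|F\|^2$ for all real $F\in L^2(\M)^K$ of mean zero. Equivalently, for every real $F\in L^2(\M)^K$,
\begin{equation}\label{eq_gap}
\Bigl\|F-\int_\M F\,dm\Bigr\|\le\|F\circ a_{t_0}-F\|.
\end{equation}

\subsection{The Hodge norm and its derivatives}\label{sec_hodge}

For $Y\in\T$ let $\Omega(Y)\cong\mathbb C^g$ be the space of holomorphic $1$-forms on the compactification of $Y$, with the Hermitian product $\langle\omega,\omega'\rangle=\frac\ii2\int\omega\wedge\overline{\omega'}$. Each $v\in H_1(\bar S,\R)$ determines a form $\omega_v$ by the condition $\int_v\omega=\langle\omega,\omega_v\rangle$ for all $\omega\in\Omega(Y)$. The map $v\mapsto\omega_v$ is an isomorphism of real vector spaces, and $|v|_Y=\|\omega_v\|$ is the \textit{Hodge norm}. By the Riemann bilinear relations, $\operatorname{Im}\langle\omega_v,\omega_{v'}\rangle$ is the intersection form up to sign. So the lattice $H_1(\bar S,\Z)$ has covolume one in the Hodge norm for every $Y$. For $v\ne0$ we put
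\[ u_v(Y)=\log|v|_Y,\qquad e_v=\omega_v/\|\omega_v\|. \]

For $q\in\Q$ consider the symmetric bilinear form
\[ B_q(\omega,\omega')=\int\frac{\omega\,\omega'}{q}\,|q| \]
on $\Omega(\pi(q))$, where $|q|$ is the area form of $q$. By the Cauchy--Schwarz inequality its singular values lie in $[0,1]$. Let $b(q)$ be the smallest singular value, and let $V(q)$ be the sum of the squares of all $g$ of them. Both $b$ and $V$ are continuous $K$-invariant functions on $\M$.

\begin{lemma}[Forni \cite{Fo}]\label{le_forni}
For a primitive class $v\in H_1(\bar S,\Z)$,
\[ \nabla u_v=B_q(e_v,e_v),\qquad \Delta u_v=4\|B_q(e_v,\cdot)\|^2-2|B_q(e_v,e_v)|^2. \]
\end{lemma}
\begin{proof}
We include the computation in order to fix the constants. Take a symplectic basis whose first $a$-cycle is $v$. Let $\omega_1,\ldots,\omega_g$ be the normalized holomorphic forms, and let $\Pi(z)$ be the period matrix of $Y_z$. The Gram matrix of the $\omega_j$ is $M=\operatorname{Im}\Pi$. Hence $\omega_v=\sum w_j\omega_j$, where $w$ is the first column of $M^{-1}$, and $|v|^2=(M^{-1})_{11}$.

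The matrix $\Pi(z)$ is holomorphic in $z$. Rauch's formula gives $\Pi'(0)=-2\ii B$, where $B_{jk}=B_q(\omega_j,\omega_k)$. So at $z=0$ we have $\partial_zM=-B$, $\partial_{\bar z}M=-\bar B$ and $\partial_z\partial_{\bar z}M=0$. It follows that
\begin{align*}
\partial_z|v|^2&=w^{T}Bw=B_q(\omega_v,\omega_v),\\
\partial_z\partial_{\bar z}|v|^2&=2\,w^{T}\bar BM^{-1}Bw=2\|B_q(\omega_v,\cdot)\|^2.
\end{align*}
Now apply \eqref{eq_disc} to $u_v=\frac12\log|v|^2$.
\end{proof}

Much stronger non-degeneracy results than the next one are proved in \cite{Fo}. For us a single example is enough.

\begin{lemma}\label{le_nondegenerate}
We have $\int_\M b^2\,dm>0$.
\end{lemma}
\begin{proof}
Since $b$ is continuous and $m$ has full support, it suffices to find one $q$ with $B_q$ non-degenerate. Take the curve $y^2=z^{2g+2}-1$ with any $n$ marked points, and the basis $\omega_j=z^jdz/y$, $0\le j\le g-1$. Let $q=c\,\omega_0\omega_{g-1}$, with $c>0$ chosen so that the area is one. Then
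\[ B_q(\omega_j,\omega_k)=c^{-1}\int z^{j+k-g+1}|q|. \]
The form $|q|$ is invariant under multiplication of $z$ by a root of unity of order $2g+2$. Hence the integral vanishes unless $j+k=g-1$, in which case it equals one. The matrix of $B_q$ is thus antidiagonal and invertible.
\end{proof}

The Kontsevich--Forni formula, in its version for quadratic differentials \cite[Section 3]{EKZ}, states that the sum $\Lambda_{g,n}=\lambda_1^++\dots+\lambda_g^+$ of Lyapunov exponents for the stratum $\Q(1^{4g-4+n},-1^n)$ satisfies
\begin{equation}\label{eq_KF}
\Lambda_{g,n}=\int_\M V\,dm.
\end{equation}
Apart from this identity, we need only the following information about $\Lambda_{g,n}$.

\begin{theorem}[{Chen--M\"oller--Sauvaget \cite[Corollaries 1.7 and 1.8]{CMS}}]\label{th_CMS}
For fixed $g\ge1$ one has $\Lambda_{g,n}=O(n^{-1/2})$ as $n\to\infty$. For $n\ge2$,
\[ \Lambda_{1,n}=\frac{2\,(2n-3)!!}{(2n-2)!!+(2n-3)!!}. \]
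\end{theorem}

\section{General results}\label{sec_general}

\subsection{From geodesics to mapping classes}

The stabilizer of a curve is infinite, so the comparison of $h_{g,n}(L,x)$ with $N_{\Gamma_x}(L)$ needs an argument in each direction. These are supplied by the next two lemmas.

\begin{lemma}\label{le_completion}
Let $c=(c_1,\ldots,c_k)$, $k\ge1$, be a tuple of disjoint, pairwise non-isotopic oriented curves. There is $C>0$ such that for every $c'\in\Gamma c$ one can find $\phi\in\Gamma$ with $\phi c=c'$ and $\|\phi\|\le C\ell(c')$.
\end{lemma}
\begin{proof}
Call a finite connected graph in $S$ \textit{cellular} if each of its faces is an open disc with at most one puncture. Realize $c'$ by geodesics. Then $\sigma\cup c'$ is a cellular graph. Let $\mathcal G$ be a minimal cellular subgraph of it containing $c'$. The total length of $\mathcal G$ is at most $\ell(\sigma)+\ell(c')$.

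By minimality, $\mathcal G$ has no vertex of valence one. Also, no edge outside $c'$ separates an unpunctured face from a different face, since such an edge could be deleted. Thus an unpunctured face is the only face in its component of $S\setminus c'$, and $\mathcal G$ has at most $n+k+1$ faces. Suppress the vertices of valence two. By Euler's formula, the number of edges is now bounded in terms of $g$, $n$ and $k$. Hence the pairs $(\mathcal G,c')$ belong to finitely many classes under orientation-preserving homeomorphisms of $S$ fixing the punctures.

In each class choose a representative of the form $(\mathcal G_j,c)$. Choose also closed edge paths in $\mathcal G_j$ homotopic in $S$ to the curves of $\sigma$. Let $C_1$ bound the total number of edges in these paths, for all $j$. If $\phi$ takes $(\mathcal G_j,c)$ to $(\mathcal G,c')$, then
\[ \ell(\phi\sigma)\le C_1\bigl(\ell(\sigma)+\ell(c')\bigr). \]
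Since $\ell(c')$ is at least the systole of $X$, Lemma \ref{le_norm} finishes the proof.
\end{proof}

The next lemma uses domains of discontinuity in $\PMF$, in the spirit of \cite{MP}.

\begin{lemma}\label{le_two}
There are oriented curves $\gamma_1,\gamma_2$ in the class $x$ and compact proper subsets $Z_1,Z_2\subset\PMF$ with the following properties. First, $Z_1\cup Z_2=\PMF$. Second, if $P_j\subset\Gamma_x$ is the stabilizer of the oriented curve $\gamma_j$, then the set
\[ A_j=\{\phi\in P_j\mid\phi Z_j\cap Z_j\ne\varnothing\} \]
is finite for $j=1,2$.
\end{lemma}
\begin{proof}
For a curve $\gamma$ consider the open set $U(\gamma)=\{[\xi]\mid(\gamma,\xi)\in\mathcal F\}$. It does not contain $[\gamma]$. The map $[\xi]\mapsto(\gamma,\xi/i(\gamma,\xi))$ from $U(\gamma)$ to $\Q$ is continuous and commutes with the stabilizer of $\gamma$. So this stabilizer acts properly discontinuously on $U(\gamma)$. It is therefore enough to find $\gamma_1,\gamma_2$ in the class $x$ with $U(\gamma_1)\cup U(\gamma_2)=\PMF$, and then to shrink this open cover to a compact one.

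The group $\Gamma_x$ contains a pseudo-Anosov class. Indeed, since $D\ge4$, there is a separating curve $\alpha$. Its image $\beta$ under a high power of any pseudo-Anosov class forms a filling pair with $\alpha$. By Thurston's construction \cite[Chapter 14]{FM}, the product of Dehn twists $\psi=T_\alpha T_\beta^{-1}$ is pseudo-Anosov. It acts trivially on $H_1(S,\Z)$, because $\alpha$ and $\beta$ are separating.

Let $\gamma$ be a curve in the class $x$. As $k\to\infty$, the classes $[\psi^{\pm k}\gamma]$ converge to two distinct uniquely ergodic points $\eta^\pm\in\Sigma$. Suppose that for every $k$ some $\xi_k\in\Sigma$ lies outside $U(\psi^k\gamma)\cup U(\psi^{-k}\gamma)$. Then there are $\zeta_k^\pm\in\Sigma$ with
\[ i(\zeta_k^\pm,\psi^{\pm k}\gamma)=i(\zeta_k^\pm,\xi_k)=0. \]
Along a subsequence we obtain limits $\zeta^\pm,\xi\in\Sigma$ with $i(\zeta^\pm,\eta^\pm)=i(\zeta^\pm,\xi)=0$. Unique ergodicity gives $\zeta^\pm=\eta^\pm$ and then $\eta^+=\xi=\eta^-$, a contradiction. So $\gamma_1=\psi^k\gamma$ and $\gamma_2=\psi^{-k}\gamma$ work for some $k$.
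\end{proof}

\begin{proposition}\label{pr_compare}
There is $C>0$ such that for all $L>0$,
\[ C^{-1}N_{\Gamma_x}(L/C)\le h_{g,n}(L,x)\le N_{\Gamma_x}(CL). \]
\end{proposition}
\begin{proof}
By Lemma \ref{le_completion}, every oriented curve of length $\le L$ in the class $x$ has the form $\phi\gamma_1$ with $\|\phi\|\le CL$. Such a $\phi$ fixes $x$. This proves the upper bound.

For the lower bound fix $\xi_0\in\PMF$ and put $H_j=\{\phi\in\Gamma_x\mid\phi^{-1}\xi_0\in Z_j\}$. Then $\Gamma_x=H_1\cup H_2$. Suppose that $\phi,\psi\in H_j$ and $\phi\gamma_j=\psi\gamma_j$. The element $\phi^{-1}\psi\in P_j$ sends $\psi^{-1}\xi_0\in Z_j$ to $\phi^{-1}\xi_0\in Z_j$, so it belongs to $A_j$. Thus the map $\phi\mapsto\phi\gamma_j$ is at most $|A_j|$-to-one on $H_j$. Its values lie in the class $x$, and $\ell(\phi\gamma_j)\le C\|\phi\|$ by Lemma \ref{le_norm}. It remains to note that one of $H_1,H_2$ contains at least half of the elements counted by $N_{\Gamma_x}(L/C)$.
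\end{proof}

\subsection{The growth rate of a subgroup of the mapping class group}

In this subsection $H$ is an arbitrary subgroup of $\Gamma$.

\begin{theorem}\label{th_EPS}
Let $0<s\le1$.
\begin{enumerate}
\item If $\lambda(H)\ge1-s^2$, then $N_H(L)\ll L^{D-1+s}$.
\item If $\lambda(H)<1-s^2$, then $N_H(L)\gg L^{D-1+s}$.
\end{enumerate}
\end{theorem}

The proof rests on a version of Sullivan's shadow lemma. Let $E_r\subset\Q$ be the preimage of the closed ball of radius $r$ about $X$. It is compact and $K$-invariant. For $\phi\in\Gamma$ and $t\in\R$ put
\[ m_r(\phi,t)=m\{q\in E_r\mid a_tq\in\phi E_r\}. \]
By the triangle inequality, the set on the right is empty unless
\begin{equation}\label{eq_window}
\bigl|\,|t|-\log\|\phi\|\,\bigr|\le2r.
\end{equation}

\begin{lemma}\label{le_shadow}
\leavevmode
\begin{enumerate}
\item For every $r$ there is $C$ such that $m_r(\phi,t)\le Ce^{-Dt}$ for all $\phi$ and $t$.
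\item There are $r,c>0$ such that $\int_\R m_r(\phi,t)\,dt\ge c\|\phi\|^{-D}$ for all $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $C_1$ so that $E_r\subset A\times A$, where $A=\{\xi\in\MF\mid\ell(\xi)\le C_1\}$. The cone over the set in question lies in $(e^{-t}\phi A)\times A$. The measure of this product is $e^{-Dt}\mu(A)^2$.

(2) Let $\mathcal K$ be as in Lemma \ref{le_compact}. Choose $r$ so that $E_r$ contains all the points
\[ a_u\Bigl(\frac{\xi}{i(\xi,\eta)},\,\eta\Bigr),\quad a_u\Bigl(\xi,\,\frac{\eta}{i(\xi,\eta)}\Bigr),\qquad(\xi,\eta)\in\mathcal K,\ |u|\le2. \]
Given $\phi$, parametrize $\Q$ by
\[ q=a_u(\phi\xi/I,\,\eta),\qquad I=i(\phi\xi,\eta)=i(\xi,\phi^{-1}\eta), \]
where $u\in\R$, $\xi,\eta\in\Sigma$, and $(\phi\xi,\eta)\in\mathcal F$. Here $\phi$ acts on $\MF$, without renormalization. Since $\phi$ preserves $\mu$, the measure $\mu\times\mu$ in the coordinates $(\tau_1\phi\xi,\tau_2\eta)$ is a fixed multiple of $(\tau_1\tau_2)^{D-1}d\tau_1\,d\tau_2\,d\nu(\xi)\,d\nu(\eta)$. Substituting $\tau_1=\tau e^u/I$ and $\tau_2=\tau e^{-u}$, and integrating over $0<\tau\le1$, we get
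\begin{equation}\label{eq_hopf}
dm=c_0\,I^{-D}\,d\nu(\xi)\,d\nu(\eta)\,du,
\end{equation}
with $c_0>0$ independent of $\phi$.

Consider the pairs $(\xi,\eta)$ such that $([\phi\xi],\eta)\in\mathcal K$ and $(\xi,[\phi^{-1}\eta])\in\mathcal K$. By Lemma \ref{le_compact} and Fubini's theorem, each condition holds on a set of measure at least $3/4$. So both hold on a set of measure at least $1/2$. Take such a pair, and let $|u|\le1$ and $|t-\log I|\le1$. The first condition gives $q\in E_r$. The second gives
\[ \phi^{-1}a_tq=a_{u+t-\log I}\bigl(\xi,\,\phi^{-1}\eta/I\bigr)\in E_r. \]
In particular \eqref{eq_window} holds for $t=\log I$, so $I\le e^{2r}\|\phi\|$. Integrating \eqref{eq_hopf} over these values of $\xi,\eta,u$ and $t$, we obtain
\[ \int_\R m_r(\phi,t)\,dt\ge2c_0\,e^{-2rD}\|\phi\|^{-D}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_EPS}]
The function $F_r=\sum_{\phi\in H}\mathbf 1_{\phi E_r}$ is bounded, $K$-invariant and compactly supported on $H\bs\Q$. By \eqref{eq_unfold},
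\begin{equation}\label{eq_sum}
\langle F_r\circ a_t,F_r\rangle=\sum_{\phi\in H}m_r(\phi,t).
\end{equation}

(1) Take $r$ from Lemma \ref{le_shadow}(2). Let $n_k$ be the number of $\phi\in H$ with $e^k\le\|\phi\|<e^{k+1}$. Combining that lemma with \eqref{eq_window}, \eqref{eq_sum} and Lemma \ref{le_decay}(1), we find
\[ c\,e^{-D(k+1)}n_k\le\int_{||t|-k|\le2r+1}\langle F_r\circ a_t,F_r\rangle\,dt\le Ce^{(s-1)k}. \]
Summing the resulting bounds for $n_k$ over $0\le k\le\log L$ gives the claim.

(2) The spectral projection for $[0,1-s^2]$ is nonzero, and $\D(H)$ spans a dense subspace. So some $f\in\D(H)$ has $\rho_f([0,1-s^2])>0$. After rescaling $f$, we have $|f|\le F_r$ for some $r$. By Lemma \ref{le_decay}(2), \eqref{eq_sum}, \eqref{eq_window} and Lemma \ref{le_shadow}(1), for all large $t$,
\[ c\,e^{(s-1)t}\le\langle f\circ a_t,f\rangle\le\langle F_r\circ a_t,F_r\rangle\le Ce^{-Dt}N_H(e^{t+2r}). \]
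Now put $t=\log L-2r$.
\end{proof}

\subsection{General lower bound}

\begin{lemma}\label{le_stabilizer}
The stabilizer $P\subset\Gamma$ of an oriented non-separating curve $\gamma$ satisfies $N_P(L)\gg L^{D-1}$.
\end{lemma}
\begin{proof}
Cutting $S$ along the geodesic $\gamma$ gives a surface of genus $g-1$ with $n$ punctures and two boundary components. By Mirzakhani's theorem, in the form given in \cite[Theorem 3.1]{P} for bordered surfaces, the number of simple closed geodesics $\beta$ of length $\le L$ in its interior is $\gg L^{6(g-1)-6+2(n+2)}=L^{D-2}$.

Orient each $\beta$ arbitrarily. The pairs $(\gamma,\beta)$ lie in finitely many $\Gamma$-orbits, with representatives $(\gamma,\beta_1),\ldots,(\gamma,\beta_p)$. Lemma \ref{le_completion} provides $\phi_\beta\in P$ which takes some $\beta_j$ to $\beta$ and has $\|\phi_\beta\|\le CL$. Since $\phi_\beta$ fixes $\gamma$, we have $i(\phi_\beta\sigma,\gamma)=i(\sigma,\gamma)$. Therefore, for every integer $k$ with $|k|\le L$,
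\[ \ell(T_\gamma^k\phi_\beta\sigma)\le\ell(\phi_\beta\sigma)+|k|\,i(\sigma,\gamma)\,\ell(\gamma)\le C'L. \]
By Lemma \ref{le_norm}, the elements $T_\gamma^k\phi_\beta\in P$ have norm at most $C''L$. Each of them arises from at most $p$ pairs $(\beta,k)$, because $\beta$ is the image of one of the $\beta_j$ under it. The number of pairs $(\beta,k)$ is $\gg L^{D-1}$.
\end{proof}

\begin{proposition}\label{pr_lower}
We have $\lambda_{g,n}<1$.
\end{proposition}
\begin{proof}
We use the notation of Lemma \ref{le_two}. The group $\Gamma$ is residually finite \cite{Gr}, so $P_j$ has a finite index subgroup $P_j'$ containing no nontrivial element of $A_j$. The sets $O_j=\PMF\setminus Z_j$ are nonempty and disjoint. A nontrivial element of $P_1'$ maps $O_2\subset Z_1$ into $O_1$. Likewise, a nontrivial element of $P_2'$ maps $O_1$ into $O_2$. Both groups are infinite, so by the ping-pong lemma they generate the free product $P_1'*P_2'\subset\Gamma_x$.

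Consider the series
\[ \mathcal P_j(\theta)=\sum_{1\ne\phi\in P_j'}\|\phi\|^{-\theta}. \]
They diverge at $\theta=D-1$, by Lemma \ref{le_stabilizer} and finiteness of the index. By monotone convergence there is $\theta\in(D-1,D)$ such that $\mathcal P_1(\theta)$ and $\mathcal P_2(\theta)$ both lie in $(1,\infty]$. Alternating words in the free product are distinct and the norm is submultiplicative. Hence
\[ \sum_{\phi\in\Gamma_x}\|\phi\|^{-\theta}\ge\sum_{k\ge1}\bigl(\mathcal P_1(\theta)\mathcal P_2(\theta)\bigr)^k=\infty. \]
If $\lambda_{g,n}\ge1$, then Theorem \ref{th_EPS}(1) applies with every $s\in(0,1]$, and the series on the left converges. This is a contradiction.
\end{proof}

\subsection{General upper bound}

\begin{proposition}\label{pr_upper}
We have $\lambda_{g,n}>0$.
\end{proposition}
\begin{proof}
Let $f\in\D(\Gamma_x)$ with $\|f\|=1$, and put $\varepsilon=\|\nabla f\|$. The functions $u=u_{\bar x}$ and $\tilde b(q)=\|B_q(e_{\bar x},\cdot)\|$ are $\Gamma_x$-invariant. Lemma \ref{le_forni} shows that $|\nabla u|\le\tilde b$ and $\Delta u\ge2\tilde b^2$. The measure $m$ is $G$-invariant and $f$ has compact support, so we may integrate by parts on $\Gamma_x\bs\Q$:
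\[ 2\|\tilde bf\|^2\le\int f^2\Delta u\,dm=-2\sum_{j=1}^2\int f\,\partial_jf\,\partial_ju\,dm\le2\varepsilon\,\|\tilde bf\|. \]
Since $b\le\tilde b$, we conclude that $\|bf\|\le\varepsilon$.

Define a $K$-invariant function on $\M$ by
\[ F(q)=\Bigl(\sum_{\phi\in\Gamma_x\bs\Gamma}f(\phi q)^2\Bigr)^{1/2}. \]
By \eqref{eq_unfold}, $\|F\|=1$ and $\|bF\|=\|bf\|\le\varepsilon$. The triangle inequality in $\ell^2(\Gamma_x\bs\Gamma)$ gives
\[ \|F\circ a_{t_0}-F\|\le\|f\circ a_{t_0}-f\|\le t_0\|\partial_1f\|\le t_0\varepsilon. \]
Let $c\ge0$ be the mean of $F$. By \eqref{eq_gap}, $\|F-c\|\le t_0\varepsilon$, and so $c\ge1-t_0\varepsilon$. Using $0\le b\le1$, we get
\[ \varepsilon\ge\|bF\|\ge c\,\|b\|_{L^2(\M)}-t_0\varepsilon\ge\|b\|_{L^2(\M)}-2t_0\varepsilon. \]
Hence $\lambda_{g,n}\ge(1+2t_0)^{-2}\int_\M b^2\,dm$ by \eqref{eq_rayleigh}. This is positive by Lemma \ref{le_nondegenerate}.
\end{proof}

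\subsection{Proof of Theorem \ref{th_general}}

By Propositions \ref{pr_lower} and \ref{pr_upper}, the number $s_0=\sqrt{1-\lambda_{g,n}}$ lies in $(0,1)$. Set
\begin{equation}\label{eq_delta}
\delta_{g,n}=D-1+\sqrt{1-\lambda_{g,n}}.
\end{equation}
Apply Theorem \ref{th_EPS} to $H=\Gamma_x$, with $s=s_0$ in part (1) and with $s=s_0-\varepsilon$, $0<\varepsilon<s_0$, in part (2). We obtain
\[ L^{\delta_{g,n}-\varepsilon}\ll N_{\Gamma_x}(L)\ll L^{\delta_{g,n}}. \]
Proposition \ref{pr_compare} transfers both bounds to $h_{g,n}(L,x)$. \qed

\subsection{Proof of Theorem \ref{th_spectral}}

The Hodge norm sees only the image $\bar x$ of $x$. So we begin by passing to the stabilizer $\Gamma_{\bar x}\supset\Gamma_x$ of $\bar x$, using the standard argument for amenable coverings (compare \cite{Br}).

\begin{lemma}\label{le_amenable}
We have $\lambda(\Gamma_x)\le\lambda(\Gamma_{\bar x})$.
\end{lemma}
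\begin{proof}
For $\phi\in\Gamma_{\bar x}$ the class $\kappa(\phi)=\phi x-x$ lies in the subgroup generated by loops around the punctures. The group $\Gamma$ acts trivially on that subgroup. Hence $\kappa$ is a homomorphism with kernel $\Gamma_x$. Identify its image with $\Z^k$; we may assume $k\ge1$.

Since the action on $\T$ is properly discontinuous, there is a smooth function $p\ge0$ on $\T$ such that the sum $\sum_{\phi\in\Gamma_{\bar x}}p(\phi^{-1}Y)$ is locally finite and equals one. The smooth map
\[ J\colon\T\to\R^k,\qquad J(Y)=\sum_{\phi\in\Gamma_{\bar x}}p(\phi^{-1}Y)\,\kappa(\phi), \]
satisfies $J(\phi Y)=J(Y)+\kappa(\phi)$. We view it as a map on $\Q$.

Take $f\in\D(\Gamma_{\bar x})$ and $w\in C_c^\infty(\R^k)$ with $\int w^2=1$. Then $f_T=f\cdot w(J/T)$ belongs to $\D(\Gamma_x)$. The derivatives $\partial_jJ$ are $\Gamma_{\bar x}$-invariant, so they are bounded on the support of $f$. Therefore $\nabla f_T$ differs from $w(J/T)\nabla f$ by a function of size $O(1/T)$, supported on a set of measure $O(T^k)$. The Riemann sums $T^{-k}\sum_{l\in\Z^k}w((y+l)/T)^2$ tend to one uniformly in $y\in\R^k$ as $T\to\infty$. By \eqref{eq_unfold}, it follows that
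\[ T^{-k}\|f_T\|^2\to\|f\|^2,\qquad T^{-k}\|\nabla f_T\|^2\to\|\nabla f\|^2. \]
The lemma now follows from \eqref{eq_rayleigh}.
\end{proof}

\begin{proposition}\label{pr_variational}
Let $\chi$ be the sum of a real constant and a function from $\D(\Gamma)$. Then
\begin{equation}\label{eq_variational}
\lambda_{g,n}\int_\M\chi^2\,dm\le\int_\M\Bigl(|\nabla\chi|^2+\frac{2g}{g+1}\,V\chi^2\Bigr)dm.
\end{equation}
\end{proposition}
\begin{proof}
First let $\chi\in\D(\Gamma)$. Take a real function $w\in C_c^\infty(\R)$ with $\int w^2=1$, and put $p(y)=e^{-gy}w(y)$. Then
\begin{equation}\label{eq_radial}
\int_\R p^2e^{2gy}dy=1,\qquad\int_\R(p')^2e^{2gy}dy=\int_\R(w'-gw)^2dy=g^2+\|w'\|^2.
\end{equation}
Consider the function
\[ f_T=\chi\cdot p(u_{\bar x}-\log T). \]
Over a compact subset of $\T$ the Hodge norms are uniformly equivalent, so only finitely many integral classes have norm below a given bound somewhere on that subset. Hence $f_T$ has compact support on $\Gamma_{\bar x}\bs\Q$, and $f_T\in\D(\Gamma_{\bar x})$.

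The map $\phi\mapsto\phi^{-1}\bar x$ is a bijection from $\Gamma_{\bar x}\bs\Gamma$ onto the set of primitive vectors $v\in H_1(\bar S,\Z)$. Write $y_v=\log|v/T|_{\pi(q)}$. By \eqref{eq_unfold} and Lemma \ref{le_forni},
\begin{align*}
\|f_T\|^2&=\int_\M\ \sum_{v\text{ primitive}}\chi^2p(y_v)^2\,dm,\\
\|\nabla f_T\|^2&=\int_\M\ \sum_{v\text{ primitive}}\bigl|p(y_v)\nabla\chi+\chi\,p'(y_v)B_q(e_v,e_v)\bigr|^2dm.
\end{align*}

For fixed $q$, each summand is a continuous compactly supported function of $v/T$. Primitive vectors of a lattice of rank $2g$ and covolume one equidistribute under rescaling, with density $1/\zeta(2g)$. So after division by $T^{2g}$ each sum converges to $1/\zeta(2g)$ times the corresponding integral over $\Omega(\pi(q))$. The normalized sums are bounded uniformly for $T\ge1$ and $q$ in the support of $\chi$. We may therefore pass to the limit under the integral over $\M$.

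To compute the limits, use polar coordinates on $\Omega(\pi(q))$, with logarithmic radius $y$ and direction $\omega$, $\|\omega\|=1$. Lebesgue measure is a constant multiple of $e^{2gy}dy\,d\omega$, where $d\omega$ is the uniform probability measure on the unit sphere. By Takagi's factorization, in a suitable orthonormal basis $B_q(\omega,\omega)=\sum b_jz_j^2$. Here $z_j$ are the coordinates of $\omega$, and $b_j$ are the singular values of $B_q$. On the unit sphere of $\mathbb C^g$, the functions $z_j^2$ and $z_j^2\bar z_k^2$ with $j\ne k$ have mean zero, while $|z_j|^4$ has mean $2/(g(g+1))$. Thus
\[ \int B_q(\omega,\omega)\,d\omega=0,\qquad\int|B_q(\omega,\omega)|^2d\omega=\frac{2V(q)}{g(g+1)}. \]
The first identity removes the cross term in $\|\nabla f_T\|^2$. Using \eqref{eq_radial}, we obtain, with a constant $c_g>0$ depending only on $g$,
\begin{align*}
T^{-2g}\|f_T\|^2&\longrightarrow c_g\int_\M\chi^2\,dm,\\
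T^{-2g}\|\nabla f_T\|^2&\longrightarrow c_g\int_\M\Bigl(|\nabla\chi|^2+\frac{2\,(g^2+\|w'\|^2)}{g(g+1)}\,V\chi^2\Bigr)dm.
\end{align*}
By Lemma \ref{le_amenable}, $\lambda_{g,n}\|f_T\|^2\le\|\nabla f_T\|^2$. Dilating $w$ and renormalizing it makes $\|w'\|$ arbitrarily small. This proves \eqref{eq_variational} for $\chi\in\D(\Gamma)$.

It remains to approximate the constant function. Take continuous $K$-invariant compactly supported functions $\M\to[0,1]$ which equal one on an exhausting sequence of compact sets. Convolve them with a fixed smooth, compactly supported, bi-$K$-invariant probability density on $G$. The resulting functions $\chi_k\in\D(\Gamma)$ and their gradients are uniformly bounded, and $\chi_k=1$ on any given compact set for large $k$. Since $\M$ has finite mass, $\chi_k\to1$ and $\nabla\chi_k\to0$ in $L^2(\M)$. As $V$ is bounded, \eqref{eq_variational} passes to the limit.
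\end{proof}

The first assertion of Theorem \ref{th_spectral} is \eqref{eq_delta}. The second follows from \eqref{eq_KF} and Proposition \ref{pr_variational} with $\chi=1$. Finally,
\[ D-\delta_{g,n}=1-\sqrt{1-\lambda_{g,n}}\le\lambda_{g,n}\le2\Lambda_{g,n}, \]
and the right-hand side is $O(n^{-1/2})$ by Theorem \ref{th_CMS}. \qed

\section{\texorpdfstring{Case $S_{1,n}$}{Case S1n}}\label{sec_torus}

\subsection{Main result}

In genus one the estimate of Theorem \ref{th_spectral} is explicit for every $n\ge2$, and it can be made strict. Strictness removes the $\varepsilon$ from the lower bound.

\begin{theorem}\label{th_torus}
For $n\ge2$ put
\[ \theta_n=2n-1+\sqrt{\frac{(2n-2)!!-(2n-3)!!}{(2n-2)!!+(2n-3)!!}}. \]
Then $\theta_n<\delta_{1,n}<2n$. In particular, for every hyperbolic metric on $S_{1,n}$ and every strictly primitive class $x$,
\[ h_{1,n}(L,x)\gg L^{\theta_n}. \]
\end{theorem}

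The first values are
\begin{gather*}
\theta_2=3+\sqrt{1/3}=3.577\ldots,\qquad\theta_3=5+\sqrt{5/11}=5.674\ldots,\\
\theta_4=7+\sqrt{11/21}=7.723\ldots
\end{gather*}
Theorem \ref{th_main} is the case $n=2$. We need one more observation.

\begin{lemma}\label{le_nonconstant}
For $g=1$ and $n\ge2$, the function $V$ is not almost everywhere constant on $\M$.
\end{lemma}
\begin{proof}
Let $\omega$ be a holomorphic $1$-form of norm one on the torus. Then $V(q)=|B_q(\omega,\omega)|^2$, and
\[ |B_q(\omega,\omega)|\le\int\Bigl|\frac{\omega^2}{q}\Bigr|\,|q|=1. \]
Equality holds exactly when the meromorphic function $\omega^2/q$ has constant argument, that is, when it is constant. So $V(\omega^2)=1$, while $V(q)<1$ whenever $q$ has a pole. Such $q$ exist, because the quadratic differentials with at most simple poles at the punctures form a space of dimension $n\ge2$. The lemma follows, since $V$ is continuous and $m$ has full support.
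\end{proof}

\subsection{Proof of Theorem \ref{th_torus}}

Write $\Lambda=\Lambda_{1,n}$. By \eqref{eq_KF} and Lemma \ref{le_nonconstant}, $V-\Lambda$ is a nonzero element of $L^2(\M)^K$ with mean zero. By density there is $\chi_0\in\D(\Gamma)$ with $\int_\M(V-\Lambda)\chi_0\,dm<0$. Apply Proposition \ref{pr_variational} to $\chi=1+t\chi_0$. Since $2g/(g+1)=1$, we obtain
\begin{align*}
(\lambda_{1,n}-\Lambda)\int_\M\chi^2\,dm&\le\int_\M\bigl(|\nabla\chi|^2+(V-\Lambda)\chi^2\bigr)dm\\
&=2t\int_\M(V-\Lambda)\chi_0\,dm+O(t^2).
\end{align*}
The last expression is negative for small $t>0$. Hence $\lambda_{1,n}<\Lambda$. By \eqref{eq_delta} and Theorem \ref{th_CMS},
\[ \delta_{1,n}>2n-1+\sqrt{1-\Lambda}=\theta_n. \]
The inequality $\delta_{1,n}<2n$ is part of Theorem \ref{th_general}. The same theorem with $\varepsilon=\delta_{1,n}-\theta_n$ gives $h_{1,n}(L,x)\gg L^{\theta_n}$. \qed

\end{document}
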